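\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[teo]{Remark}
\newtheorem*{defi}{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\rk}{rk}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IG}{\mathbb{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
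\newcommand{\Pol}{\mathcal{P}ol}
\newcommand{\BB}{\mathrm{BB}}

\begin{document}
\title[Modular compactifications for lattice polarized symplectic varieties]{Lattice polarized symplectic varieties and their modular compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every deformation type of irreducible holomorphic symplectic manifolds, we show that the whole arithmetic quotient of the lattice polarized period domain is the coarse space of a smooth separated moduli stack. We then study the compactifications of this stack by polarized semi-log canonical varieties, with no auxiliary divisor. All of them are semitoroidal and, for manifolds of dimension at least four, every sufficiently fine projective strictly simplicial fan occurs.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this article is the moduli theory of lattice polarized irreducible holomorphic symplectic (IHS) manifolds. Given a hyperbolic lattice $M$ and a chamber $K$ of its positive cone, Camere \cite[\S 3]{Ca} identified the moduli space of $K$-general $M$-polarized manifolds with the complement of two collections of Heegner divisors in a quotient $F=D_M^+/\Gamma$. Camere also studied the Baily--Borel compactification $F^{\BB}$, leaving open the geometric meaning of its boundary. We give a modular meaning both to the missing divisors and to toroidal boundaries of $F$.

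For $K3$ surfaces, Alexeev and Engel \cite{AE2} showed that all of $F$ is the coarse space of a separated stack of surfaces with $ADE$ singularities, and they expected an analogue in higher dimension. In \cite{AE1} they asked which toroidal or semitoroidal compactifications parametrize geometric objects. They obtained a semitoroidal one in each degree by choosing a distinguished divisor on the surfaces.

We do not choose a divisor. We call a compactification \emph{modular} if the universal family extends over it to a flat family of polarized semi-log canonical (slc) varieties with trivial dualizing sheaf, each of which has finitely many automorphisms and occurs finitely often. The precise definition is in \S\ref{comp}; general classes and strictly simplicial fans are defined in \S\ref{prel}.

\begin{teo}\label{main}
Fix any deformation type of IHS manifolds of dimension $2n$, with lattice $L$. Let $M\subset L$ be a primitive hyperbolic sublattice with $\rk M\le \rk L-3$, and let $h\in M$ be a general class.
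\begin{enumerate}
\item The $(M,h)$-polarized symplectic varieties form a smooth separated Deligne--Mumford stack $\cF$ whose coarse space is the whole of $F$.
\item For every projective strictly simplicial fan $\Sigma$, the universal family extends over a finite cover of the toroidal compactification $F^\Sigma$ to a flat family of polarized slc varieties with trivial dualizing sheaf. This family is non-constant along every complete curve.
\item If $n\geq 2$, there is a fan $\Sigma_0$ such that, for \emph{every} projective strictly simplicial refinement $\Sigma$ of $\Sigma_0$, the variety $F^\Sigma$ is the coarse space of a modular compactification of $\cF$.
\item Conversely, the coarse space of every modular compactification of $\cF$ is semitoroidal.
\end{enumerate}
\end{teo}

Thus, for $n\geq2$, the modular and the toroidal compactifications of $F$ are cofinal in each other. We do not determine $\Sigma_0$, and we do not prove (3) for all fans; see Remark \ref{open}.

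For $\rk M=1$, the filling of the period space by singular symplectic varieties is discussed in \cite{KLSV} and \cite[\S 8]{OO}. Compact moduli of Calabi--Yau varieties with a divisor are constructed in \cite{KX}. Our notion of modularity is close to the weak K-moduli of Odaka \cite{Od}.

We prove (1) in \S\ref{sympl}, combining the small cones of \cite{AE2} with Namikawa's deformation theory. In \S\ref{degen} we study degenerations near a boundary point. Flatness comes from Koll\'ar's criterion for local stability, used in a similar way by Blum and Liu \cite{BL}. Along a boundary stratum the fibres have constant combinatorial type, as in the $K3$ families of Friedman and Scattone \cite{FS}; we prove this with the limit measures of Boucksom and Jonsson \cite{BJ}. The key step is Proposition \ref{aut}: a one-parameter group of automorphisms of a fibre would contradict the non-degeneracy of the Beauville--Bogomolov--Fujiki form. The global statements (2)--(4) are proved in \S\ref{comp}.

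\section{Preliminary notions}\label{prel}

\subsection{Lattice polarized IHS manifolds}

We work over $\IC$ and refer to \cite{Ma}. Fix a connected component $\cM_L^+$ of the moduli space of marked IHS manifolds $(X,\phi)$ of dimension $2n$, and let $q$ be the form on $L$. Let $M$ be as in Theorem \ref{main}, put $N=M^\perp$, and let $C_M$ be a component of the positive cone of $M$. We denote by $D_M^+$ the component of
\[
\{[\sigma]\in\IP(N_\IC)\mid q(\sigma)=0,\ (\sigma,\bar\sigma)>0\}
\]
over which $\phi^{-1}(C_M)$ lies in the positive cone of $X$. Its preimage under the period map is $\cM_M^+\subset\cM_L^+$. We write $i=\phi^{-1}|_M:M\to\Pic(X)$.

Let $\Gamma\subset O(N)$ be the image of the group of monodromy operators that fix $M$ pointwise. The monodromy group has finite index in $O(L)$ \cite{Ve}, so $\Gamma$ is arithmetic and $F=D_M^+/\Gamma$ is quasi-projective.

The period map is a surjective local isomorphism, and its fibre through $(X,\phi)$ is in bijection with the K\"ahler-type chambers of $X$ \cite[Theorem 5.16]{Ma}. Birational maps induce parallel transport operators. The K\"ahler cone is a chamber for the hyperplanes orthogonal to the MBM classes \cite{AV1}. If $b_2\geq5$, the squares of the primitive MBM classes are bounded in the deformation class \cite{AV2}.

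Let $\delta=\delta_M+\delta_N$ be a primitive MBM class on a member of $\cM_M^+$, with $\delta_M\in M^*$ and $\delta_N\in N^*$. Then $\delta_N^2\le0$, so $\delta_M^2\geq\delta^2$. If $\rk M\geq2$, then $b_2\geq5$, and so the hyperplanes $\delta_M^\perp$ with $\delta_M\neq0$ are locally finite in $C_M$. If $\rk M=1$ they do not meet $C_M$. A class $h\in M\cap C_M$ is \emph{general} if it lies on none of them. We fix such a class.

\subsection{Toroidal compactifications}

By a \emph{fan} we mean a $\Gamma$-admissible collection of cone decompositions \cite{AMRT}. It is \emph{strictly simplicial} if it is simplicial and the rays of each cone give pairwise distinct boundary divisors of $F^\Sigma$. Barycentric subdivisions have this property, so every fan has a projective strictly simplicial refinement. If $\Sigma$ is projective, some divisor supported on the boundary of $F^\Sigma$ is ample over $F^{\BB}$.

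The Hodge bundle $\lambda$ is an ample $\IQ$-line bundle on $F^{\BB}$, and its pull-back to $F^\Sigma$ is Mumford's extension \cite{Mu}. By \cite{AE1}, a normal compactification $\overline F$ of $F$ is \emph{semitoroidal} if and only if there are morphisms of compactifications $F^\Sigma\to\overline F\to F^{\BB}$ for some $\Sigma$.

\subsection{Log canonical pairs}

We follow \cite{Ko13}. An intersection of log canonical (lc) centres is a union of lc centres. We count the irreducible components of an slc variety among its lc centres. Besides adjunction and \cite{BCHM}, we use two results.

\begin{lem}[{\cite[18.22]{Ko92}, \cite[Proposition 34]{dFKX}}]\label{count}
Suppose that the boundary of an lc pair contains the sum of $c$ reduced $\IQ$-Cartier divisors passing through a point $x$ of codimension at most $c$. Then $x$ has codimension $c$, and near $x$ the pair is an abelian quotient of a simple normal crossing (snc) pair, the given divisors corresponding to the coordinate hyperplanes.
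\end{lem}

An effective divisor $E$ on $Y$ is \emph{very exceptional} for a contraction $Y\to Z$ if it is vertical and every prime divisor of $Z$ is the image of a prime divisor not contained in $E$.

\begin{teo}[{\cite[Theorem 1.8]{Bi}}]\label{birkar}
Let $(Y,\Theta)$ be $\IQ$-factorial and dlt, with $K_Y+\Theta\sim_{\IQ,Z}E$ and $E\geq0$ very exceptional. Then a minimal model program over $Z$ with ample scaling terminates, and the divisors it contracts are exactly the components of $E$.
\end{teo}

\subsection{Essential skeleta}\label{skel}

Consider a smooth projective family $Y_s$ over a punctured curve with parameter $s$, and a non-zero regular relative form $\eta$ of top degree. On an snc model, a component $B$ of the special fibre has weight $(1+\ord_B(\eta\wedge ds/s))/\ord_B(s)$. Let $\kappa$ be the least weight. The components of weight $\kappa$ span the \emph{skeleton}, a space of valuations independent of the model. If $d$ is its dimension, then by \cite{BJ}
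\begin{equation}\label{bj}
\int_{Y_s}|\eta|^2\ \sim\ c_d\,|s|^{2\kappa}\,\bigl|\log|s|\bigr|^d\sum_\sigma\vol(\sigma)\int_{W_\sigma}|\Res\eta|^2 .
\end{equation}
Here $\sigma$ runs over the $d$-dimensional cells, $\vol$ is the normalized lattice volume, $W_\sigma$ is the stratum of $\sigma$, and $c_d>0$ is a universal constant.

The skeleton is connected if $p_g(Y_s)=1$ \cite[\S 5.3]{MN}. If $\eta$ has no zeros, it is also pure-dimensional and connected in codimension one \cite[\S 4]{NX}. If $\eta$ generates the dualizing sheaf of a model with slc special fibre $Y_0$, then $\kappa=0$, and the centres of the points of the skeleton are the lc centres of $Y_0$.

\section{Polarized symplectic varieties}\label{sympl}

Let $\cM^h\subset\cM_M^+$ be the locus where $i(h)$ is nef. For $(X,\phi)\in\cM^h$, the class $i(h)$ defines a crepant contraction $X\to\overline X$. Since $h$ is general, all classes of $M_\IR$ near $h$ are nef. Hence $i(M)$ is trivial on the contracted curves, and it descends to $\overline X$ by the base-point-free theorem.

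\begin{defi}
An \emph{$(M,h)$-polarized symplectic variety} is a pair $(\overline X,\ i:M\to\Pic(\overline X))$ obtained in this way. The stack $\cF$ parametrizes flat projective families, with a homomorphism from $M$ to the relative Picard scheme, all of whose fibres are such pairs.
\end{defi}

\begin{teo}\label{stack}
The stack $\cF$ is a smooth separated Deligne--Mumford stack, and the period map is an isomorphism from its coarse space onto $F$. The variety $\overline X$ is singular if and only if some MBM class of $X$ lies in $\phi^{-1}(N)$.
\end{teo}

\begin{proof}
The last assertion holds because $\overline X$ is smooth exactly when $i(h)$ is ample, and $h$ is general.

Let $\mathcal G$ be the algebraic stack of projective varieties with canonical singularities, trivial canonical bundle and $h^1(\cO)=0$, equipped with a homomorphism $M\to\Pic$ making $h$ ample. In such a family over a discrete valuation ring, the special fibre is the only vertical divisor of discrepancy zero, by inversion of adjunction. An isomorphism between the generic fibres of two families therefore extends in codimension one. As it respects the ample classes, it extends everywhere. So $\mathcal G$ is separated and Deligne--Mumford. Let $G$ be its coarse space.

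Take $(X,\phi)\in\cM^h$. By \cite[Theorem 2.2]{Na1}, the Kuranishi space $\Def(\overline X)$ is smooth, and the contraction extends to the Kuranishi families over a finite surjective map $\Def(X)\to\Def(\overline X)$. Since $h^2(\cO_{\overline X})=1$, the locus where a basis of $M$ deforms is cut out by $\rk M$ functions on $\Def(\overline X)$. They pull back to the period equations $(\sigma,m)=0$, whose differentials are independent. Their own differentials are thus independent, and $\mathcal G$ is smooth at $(\overline X,i)$. Moreover, the deformations of $(\overline X,i)$ are exactly the contractions of the nearby members of $\cM_M^+$. So $\cM^h$ is open, and we obtain an open holomorphic map $\cM^h\to G$.

The period map $\cM^h\to D_M^+$ is surjective. Indeed, a Hodge monodromy operator moves $i(h)$ into the closed movable cone \cite[\S 6]{Ma}. Finitely many flops then make it nef \cite{BCHM}, and flops preserve smoothness \cite{Na2}.

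Over a period with Picard lattice $M$, the class $i(h)$ is ample, so the fibre of $\cM^h\to D_M^+$ is one point. Such periods are dense and $G$ is Hausdorff. Hence $\cM^h\to G$ factors through $D_M^+$, and then through $F$. The resulting map $\beta:F\to G$ is injective: an isomorphism $(\overline X,i)\cong(\overline X{}',i')$ gives a birational map $X\dashrightarrow X'$, hence a monodromy operator that fixes $M$ and identifies the periods. Thus $\beta$ is an open analytic embedding into a component $G_0$ of the normal locus of $G$.

By parallel transport of markings, the image of $\beta$ contains the Zariski open subset of $G_0$ parametrizing smooth varieties. There the period map is algebraic \cite{Bo}, so it defines a rational map $G_0\dashrightarrow F^{\BB}$. This map extends holomorphically to $\beta(F)$, hence is regular there. Conversely, if it is regular at $x$ with value $y\in F$, then $\beta(y)=x$ by continuity. So $\beta(F)$ is Zariski open and isomorphic to $F$, and $\cF$ is its preimage in $\mathcal G$.
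\end{proof}

If $h\in K$, the moduli space of $K$-general manifolds of \cite{Ca} is an open subset of the locus in $F$ where $\overline X$ is smooth.

\begin{cor}\label{gerbe}
Let $\Gamma'\subset\Gamma$ be neat of finite index, and put $F'=D_M^+/\Gamma'$. The normalization of $\cF\times_FF'$ is a gerbe over $F'$ with finite stabilizers.
\end{cor}

\begin{proof}
Locally $\cF=[S/A]$ and $F=S/\overline A$, where $S$ is smooth, $A$ is finite, and $\overline A$ is its quotient acting faithfully. By the preceding proof, a small open set $U\subset F'$ lifts to $S$. The normalization of $S\times_FU$ is the disjoint union of the graphs of the $\overline A$-translates of this lift. Its quotient by $A$ is $[U/\ker(A\to\overline A)]$, with trivial action.
\end{proof}

\section{Degenerations}\label{degen}

\subsection{Charts and models}

Let $\Sigma$ be strictly simplicial. A \emph{chart} at a point of $F^\Sigma$ is a smooth affine pointed variety $(Z,z)$, obtained from an \'etale neighbourhood in the toroidal compactification of a neat cover by a Kummer cover along the boundary. We choose coordinates $t_1,\dots,t_k,u_1,\dots,u_e$ centred at $z$ such that the boundary components are the $E_j=\{t_j=0\}$. Put $Z_0=\bigcap E_j$ and $Z^\circ=Z\setminus\bigcup E_j$. We freely pass to \'etale neighbourhoods of $z$ and extract roots of the $t_j$.

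Over the strict henselization at $z$, the complement of the boundary has fundamental group $\widehat\IZ^k$, and its cohomology is generated in degree one. Sufficiently divisible roots therefore trivialize first the band and then the class of the gerbe of Corollary \ref{gerbe}. So we may assume that $Z^\circ\to F$ lifts to $\cF$. Let $X\to Z^\circ$ be the resulting family. Let $\omega$ be a relative volume form on it which generates $\lambda^n$ over $Z$, and put $\Omega=\omega\wedge dt_1\wedge\dots\wedge du_e$.

By the Fujiki relation, the integral $\int|\omega|^2$ over a smooth fibre is a constant multiple of $(\sigma,\bar\sigma)^n$, where $\omega=\sigma^n$. The nilpotent orbit describing the period map near the boundary gives, locally on $Z$,
\begin{equation}\label{growth}
\int|\omega|^2=O\Bigl(1+\sum_j\bigl|\log|t_j|\bigr|\Bigr)^{2n}.
\end{equation}

An \emph{arc of order} $\ell\in\IZ_{>0}^k$ through $y\in Z_0$ is a germ of a smooth curve mapping to $(Z,y)$, with $\ord(t_j)=\ell_j$, whose generic point has smooth fibre. Along such an arc, with parameter $s$,
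\begin{equation}\label{asym}
\int|\omega|^2\sim c_d\,v_y(\ell)\,\bigl|\log|s|\bigr|^d ,
\end{equation}
where $d$ and $v_y$ are as follows, for a continuous positive function $c$ on $Z_0$.
\begin{itemize}
\item If $z$ lies over an open boundary curve of $F^{\BB}$, then $k=1$, $d=n$ and $v_y(\ell)=c(y)\ell_1^n$.
\item If $z$ lies over a zero-dimensional cusp, then $d=2n$ and $v_y(\ell)=c(y)\,q(\sum\ell_j\nu_j)^n$. Here the $\nu_j$ generate the cone of $z$ in the hyperbolic space of the cusp.
\end{itemize}
In the second case, the span of the $\nu_j$ contains a positive vector, so $q$ is non-degenerate on it.

\begin{defi}
A \emph{model} is a projective morphism $f:\cX\to Z$ from a normal variety, with the same generic fibre as $X$, on which $\Omega$ has neither zeros nor poles. We write $X_y$ for its fibres and $\partial\cX=f^*\sum E_j$.
\end{defi}

\begin{lem}\label{flat}
Let $T$ be an snc divisor on $Z$. On any normal variety birational to $X$ and projective over $Z$, the divisor $f^*T-\divi\Omega$ defines a sub-lc pair. A model has canonical singularities and is flat over $Z$. Its fibres are slc and Cohen--Macaulay, with trivial dualizing sheaf and $H^1(X_y,\cO)=0$.
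\end{lem}

\begin{proof}
Let $g$ be a local equation of $T$. By Fubini's theorem and \eqref{growth}, the form $|\Omega|^2/|g|^{2-2\epsilon}$ is locally integrable for every $\epsilon>0$. This is the first assertion.

A model is thus klt with Cartier canonical class, hence canonical and Cohen--Macaulay. By Lemma \ref{count}, applied to the pull-backs of coordinate hyperplanes, it is equidimensional over $Z$, and therefore flat. The fibres are slc by adjunction; compare \cite[Theorem 4.54]{Ko23}. The numbers $h^i(X_y,\cO)$ are constant by \cite{KK}.
\end{proof}

In particular, the base change of a model to a normal variety is normal as soon as its generic fibre is.

\subsection{Simplicial models}

\begin{defi}
A model is \emph{simplicial} if each $f^*E_j$ is a sum of reduced $\IQ$-Cartier divisors, called \emph{pieces}, and every lc centre of $(\cX,\partial\cX)$ of codimension $c$ lies on $c$ pieces.
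\end{defi}

Let $\cX$ be simplicial, with $k\geq1$. A \emph{stratum} is an lc centre $W\subset f^{-1}(Z_0)$ of $(\cX,\partial\cX)$. It dominates $Z_0$ by Lemma \ref{flat}. By Lemma \ref{count}, $\cX$ is toroidal at its generic point, with a simplicial cone $\sigma_W$. The orders $x_P$ of the pieces $P\supset W$ are linear coordinates on $\sigma_W$. The orders of the $t_j$ give a linear map
\[
\rho:\sigma_W\to\IR_{\geq0}^k,\qquad \rho_j=\sum_{P\text{ over }E_j}x_P .
\]
Let $\vol_W(\ell)$ be the density at $\ell$ of the push-forward under $\rho$ of the lattice measure. For a minimal stratum put $m_W(y)=\int_{W_y}|\Res_W\omega|^2$.

\begin{pro}\label{const}
After passing to an \'etale neighbourhood of $z$, the map $W\mapsto W_z$ is a bijection from the strata to the lc centres of $X_z$. At the generic point of $W_z$, the morphism $f$ is toroidal with cone $\sigma_W$. Moreover
\begin{equation}\label{mass}
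\sum_{W\ \mathrm{minimal}}m_W(z)\vol_W(\ell)=v_z(\ell).
\end{equation}
\end{pro}

\begin{proof}
Let $W$ have codimension $c$, and let $x$ be the generic point of a component of $W_z$. It has codimension at most $c+e$, and it lies on $c$ pieces and on the $e$ divisors $u_i=0$. Apply Lemma \ref{count}. The abelian group fixes the $u_i$, so \'etale locally at $x$ the variety $\cX$ is the product of the toric variety of $\sigma_W$ with a variety smooth over $Z_0$. Hence $f$ is toroidal at $x$.

We pass to an \'etale neighbourhood over which every lc centre of $(\cX,\partial\cX)$ has connected fibre over $z$, and every stratum has a section through its smooth locus over $Z_0$. The general fibres of the strata are then irreducible.

For general $y\in Z_0$, the lc centres of $X_y$ are the $W_y$, by Bertini's theorem and adjunction. The skeleton of an arc of order $\ell$ through $y$ is the union of the polytopes $\sigma_W\cap\rho^{-1}(\ell)$. Comparing \eqref{bj} with \eqref{asym}, we get \eqref{mass} with $y$ in place of $z$. If $Z_0=\{z\}$ we are done.

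Otherwise, let $y$ tend to $z$ along a general curve $T\subset Z_0$, and let $W$ be minimal. The general fibre $W_y$ is birational to a minimal lc centre of a dlt model, which is canonical with trivial canonical class. So $p_g(W_y)=1$. We apply \S\ref{skel} to a resolution of $W|_T\to T$ and the form $\Res_W\omega$.

Each component of $W_z$ has weight zero, so $\kappa\le0$. On the other hand $m_W(y)$ is bounded, by \eqref{mass} at $y$. By \eqref{bj}, it follows that $\kappa=0$ and that this skeleton has dimension zero. Being connected, it is a point. Thus $W_z$ is irreducible and $m_W(y)\to m_W(z)$. Since $v_y$ is continuous in $y$, this proves \eqref{mass}.

Now take an arc through $z$. The polytopes attached to the minimal $W_z$ lie in its skeleton, and by \eqref{mass} they account for the whole sum in \eqref{bj}. The skeleton is pure-dimensional, so they cover it. Hence every lc centre of $X_z$ is a component of some $W_z$.

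Finally, suppose that some $W_z$ is reducible. It is connected, so two of its components meet along a union of lc centres. At the generic point of such a centre, $f$ is toroidal and $W_z$ is normal. This is a contradiction.
\end{proof}

\subsection{Automorphisms of the fibres}

\begin{pro}\label{aut}
Let $n\geq2$ and let $\cX$ be a simplicial model. For every ample line bundle $\mathcal L$ on $X_z$, the group $\mathrm{Aut}(X_z,\mathcal L)$ is finite.
\end{pro}

\begin{proof}
The group is linear algebraic, so we must exclude non-trivial actions of $\IG_a$ and $\IG_m$. If $k=0$, then $X_z$ is not uniruled and there are none. Assume $k\geq1$.

A non-trivial action of $\IG_a$ on a component preserves $\omega$. In suitable birational coordinates $\omega=\omega'\wedge dx$, which has a double pole at $x=\infty$. This contradicts log canonicity.

Suppose then that $\IG_m$ acts non-trivially. Using Proposition \ref{const}, we denote a stratum and its fibre over $z$ by the same letter. The action preserves all lc centres. It fixes the minimal ones pointwise, because their resolutions carry non-zero holomorphic top forms.

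\smallskip
\emph{Step 1: adjacent cells.} Let $W$ be minimal. Call $j$ \emph{active} at $W$ if at least two pieces over $E_j$ contain $W$, and let $P$ be one of them. The facet $\{x_P=0\}$ of $\sigma_W$ is the cone of a stratum $Q$, which contains $W$ as a divisor and is generically smooth along it. The primitive monomial $\chi$ vanishing on this facet restricts to a local equation of $W$ in $Q$. Let $a(W,Q)$ be the weight of $\IG_m$ on the conormal line of $W$ in $Q$.

Suppose $a(W,Q)\ne0$. Then $Q$ is equivariantly birational to $W\times\IP^1$, with $W=\{x=0\}$. The residue of $\omega$ on $Q$ is an eigenvector with non-zero residue on $W$, so it equals $\Res_W\omega\wedge dx/x$ up to sign. It has a logarithmic pole at $x=\infty$. By adjunction, the centre of this divisor is an lc centre strictly contained in $Q$, that is, a minimal stratum $W'$.

Every minimal stratum in $Q$ is a fixed divisor, and so is one of the two ends of the general orbit. Thus $W$ and $W'$ are the only ones, and
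\begin{equation}\label{opp}
a(W',Q)=-a(W,Q),\qquad m_{W'}(z)=m_W(z).
\end{equation}
Linearize $\mathcal L$. Since it has positive degree on the orbit closures, its weights along $W$ and $W'$ differ, and the sign of the difference is determined by the sign of $a(W,Q)$.

\smallskip
\emph{Step 2: the weights of the smoothing parameters.} In the notation above, write $x_P=r\chi$ with $r>0$, and put $\xi_P(W)=r\,a(W,Q)$. For $j$ active at $W$, let $w_j(W)$ be the sum of the $\xi_P(W)$ over the pieces $P\supset W$ lying over $E_j$. We claim that $w_j(W)$ does not depend on $W$.

Since $H^1(X_z,\cO)=0$, the $\IQ$-line bundles $\cO(P)|_{X_z}$ can be linearized. Let $\mu_P(W)$ be the weight along $W$. On a component $V\not\subset P$ of $X_z$, the canonical section of $\cO(P)$ vanishes on a union of lc centres. It is therefore an eigenvector, of weight $\epsilon_P(V)$ say. If $V\supset W$, the difference $\epsilon_P(V)-\mu_P(W)$ equals $\xi_P(W)$ when $W\subset P$, and is zero otherwise. Hence
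\[
w_j(W)=\sum_P\epsilon_P(V_P)-\sum_P\mu_P(W),
\]
where $P$ runs over all pieces over $E_j$, and $V_P$ is any component through $W$ not contained in $P$. The second sum is a weight of the trivial bundle, so it is independent of $W$.

Call \emph{$j$-edge} a component of $P\cap P'\cap X_z$, for distinct pieces $P,P'$ over $E_j$. A $j$-edge lies on two components of $X_z$, and no piece over $E_j$ contains both. So we can use the same $V_P$ for all minimal $W$ on this edge, and $w_j$ takes a single value on it. Two $j$-edges that meet contain a common minimal stratum, so they have the same value.

It remains to see that the union of the $j$-edges is connected. The pieces over $E_j$ triangulate the skeleton at the generic point of $E_j$. An edge of this triangulation is an lc centre of $(\cX,\partial\cX)$ whose fibre over $z$ is a connected union of $j$-edges. The fibres given by two edges of one triangle meet. This skeleton is pure of dimension at least $n\geq2$ and connected in codimension one, so any two edges are joined by a chain of triangles. This proves the claim. We obtain a vector $w=(w_1,\dots,w_k)$.

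\smallskip
\emph{Step 3: $w=0$.} For $W$ minimal, let $\xi_W$ be the vector in the span of $\sigma_W$ whose coordinate $x_P$ is $\xi_P(W)$ if $P$ lies over an active $E_j$, and is $w_j$ if $P$ lies over an inactive $E_j$. Then $\rho(\xi_W)=w$.

Differentiate the characteristic function of $\sigma_W$ in the direction $\xi_W$, and push forward by $\rho$. The facets belonging to inactive indices map to the boundary of the orthant. On its interior we get
\[
\partial_w\vol_W=\sum_Qa(W,Q)\vol_Q ,
\]
where $Q$ runs over the strata of Step 1. Multiply by $m_W(z)$ and sum over $W$. By \eqref{opp} the non-zero terms cancel in pairs, so \eqref{mass} gives $\partial_wv_z=0$.

Over a boundary curve, $v_z$ is a multiple of $\ell_1^n$, so $w=0$. Over a zero-dimensional cusp, we find that $\sum w_j\nu_j$ is orthogonal to every $\sum\ell_j\nu_j$. The form $q$ is non-degenerate on the span of the linearly independent vectors $\nu_j$, so again $w=0$.

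\smallskip
\emph{Step 4: conclusion.} If $\xi_W=0$, the action is trivial on every component through $W$. Indeed, such a component has an invariant system of parameters at a general point of $W$, made of local equations of multiples of pieces and of lifts of coordinates on $W$. Every component contains a minimal stratum, so some $\xi_W$ is non-zero.

Since $\rho(\xi_W)=0$, a non-zero $\xi_W$ has a positive coordinate. This gives a stratum $Q$ with $a(W,Q)>0$. Step 1 then produces $W'$, and $\xi_{W'}\neq0$ by \eqref{opp}. Repeating, we obtain an infinite sequence of minimal strata along which the weight of $\mathcal L$ is strictly monotone. There are only finitely many strata, a contradiction.
\end{proof}

\section{Compactifications}\label{comp}

Let $\Pol$ be the algebraic stack of connected reduced projective schemes with an ample section of the Picard scheme. For $m\geq1$, sending $(\overline X,i)$ to $(\overline X,i(mh))$ defines a representable morphism $\cF\to\Pol$.

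\begin{defi}
A \emph{modular compactification} of $\cF$ is a normal proper Deligne--Mumford stack $\overline\cF$ with projective coarse space, containing $\cF$ as a dense open substack, together with a representable quasi-finite morphism $\overline\cF\to\Pol$. This morphism must extend the one above for some $m$, and the fibres of the corresponding family must be slc with trivial dualizing sheaf.
\end{defi}

By Zariski's main theorem, such a stack is an open substack of the normalization of $\Pol$ in $\cF$. From now on all fans are projective and strictly simplicial.

\subsection{Extending the universal family}

Let $Y^\circ\to F$ be the coarse space of the universal family over $\cF$. Fix a relatively ample divisor $H$ on $Y^\circ$ representing a multiple of $h$.

The form $\Omega/(t_1\cdots t_k)$ on a chart is canonical up to a unit on the base. Hence every normal projective $Y\to F^\Sigma$ birational to $Y^\circ$ carries a unique $\IQ$-divisor $\Theta_Y$ whose crepant pull-back to each chart is $\partial\cX-\divi\Omega$. The class $K_Y+\Theta_Y$ is the pull-back of a multiple of $\lambda$, and the pairs obtained from different fans are crepant birational. They are sub-lc by Lemma \ref{flat}. The pair $(Y^\circ,\Theta_{Y^\circ})$ is klt with effective boundary, being locally a finite quotient of a canonical variety.

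Call a divisor \emph{essential} if its log discrepancy is zero. By Lemma \ref{flat}, its centre on every $F^\Sigma$ is a closed boundary stratum. By \eqref{asym} and \S\ref{skel}, a log resolution has at least two essential components dominating each boundary divisor of $F^\Sigma$. The \emph{boundary components} of $Y$ are its prime divisors lying over $F^\Sigma\setminus F$.

Let $S$ be a finite set of essential divisors, such that each boundary divisor of $F^\Sigma$ is dominated by one of them, and let $c\in\IQ^S$. Let $\mathcal A_m$ be the sheaf on $F^\Sigma$ of rational functions on $Y^\circ$ which are sections of $mH$ over $F$ and satisfy $\ord_B\geq-mc_B$ for all $B\in S$.

\begin{lem}\label{proj}
The algebra $\bigoplus\mathcal A_m$ is finitely generated. The variety $Y_c=\Proj\bigoplus\mathcal A_m$ is normal and equals $Y^\circ$ over $F$, and its boundary components belong to $S$. Moreover:
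\begin{enumerate}
\item There is $c'$ near $c$ with a morphism $Y_{c'}\to Y_c$, such that all boundary components of $Y_{c'}$ are $\IQ$-Cartier.
\item Let $Y'\to F^\Sigma$ be normal and projective, contain $S$, and map birationally to $Y^\circ$ over $F$. Let $A$ be a relatively ample $\IQ$-divisor on $Y'$ which over $F$ is $H$ minus an effective exceptional divisor, and let $c_B$ be its coefficient along $B$. Then $Y'\dashrightarrow Y_c$ is an open immersion outside that exceptional divisor and the boundary components not in $S$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a projective compactification of $Y^\circ$ over $F^\Sigma$ containing $S$. Equip it with the closure of $\Theta_{Y^\circ}$ plus the reduced boundary, and take a $\IQ$-factorial dlt modification $(Y,\Theta')$ \cite[Theorem 1.34]{Ko13}. This modification is small over $Y^\circ$. The divisor $\Theta'-\Theta_Y$ is effective, and its components are the non-essential boundary components. It is very exceptional, so Theorem \ref{birkar} contracts it.

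Subtracting from $\Theta_Y$ a small multiple of the pull-back of the boundary of $F^\Sigma$, we now get a klt pair whose log canonical class is trivial over $F^\Sigma$. Add a much smaller multiple of the boundary components not in $S$, and apply Theorem \ref{birkar} again. The result is a $\IQ$-factorial variety $Y_S$ whose boundary components are exactly those in $S$. It again carries such a klt pair.

The divisor $H+\sum c_BB$ is big over $F^\Sigma$, and its section algebra is $\bigoplus\mathcal A_m$. So $Y_c$ is its ample model, which exists by \cite{BCHM}.

By \cite[Corollary 1.1.5]{BCHM}, a neighbourhood of $c$ splits into finitely many polyhedral regions with constant ample model, and there is a morphism $Y_{c'}\to Y_c$ whenever $c$ is in the closure of the region of $c'$. Take $c'$ in the interior of such a region of full dimension. All nearby divisors are $\IQ$-Cartier on $Y_{c'}$, which proves (1).

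For (2), the sections of $mA$ belong to $\mathcal A_m$, and on the open set in question every element of $\mathcal A_m$ is a regular section of $mA$. Since $A$ is relatively ample, the assertion follows.
\end{proof}

\begin{pro}\label{global}
For every $\Sigma$ there is a variety $Y=Y_{c'}$ with the following properties. Its boundary components are $\IQ$-Cartier and dominate boundary divisors of $F^\Sigma$, and there are at least two over each boundary divisor. On any chart with sufficiently divisible roots, the normalization $\cX$ of $Y\times_{F^\Sigma}Z$ in the function field of $X$ is a model.

Moreover, there is a fan $\Sigma_0$ such that, for all $\Sigma$ refining $\Sigma_0$, one can choose $Y$ so that these models are simplicial.
\end{pro}

\begin{proof}
Take a log resolution $Y'$ of a compactification of $Y^\circ$, with an ample divisor $A$ as in Lemma \ref{proj}(2). Let $S$ consist of its essential components that dominate boundary divisors. They all survive on $Y_c$ by (2), and (1) gives $Y$. By Abhyankar's lemma, sufficiently divisible roots make each $f^*E_j$ reduced on $\cX$. Its components are essential, so $\divi\Omega=0$ and $\cX$ is a model.

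For the second assertion, we use the subdivision of the base from \cite[\S 4]{AK}. Start with any fan $\Sigma_1$ and a log resolution $Y'$ over $F^{\Sigma_1}$, and let $S$ consist of all its essential components. By Lemma \ref{proj}(2), we get a variety $Y_1$ which equals $Y^\circ$ over $F$ and is snc at the generic point of every lc centre. The essential valuations form the finite cone complex $\mathcal C_1$ of $Y_1$. Restriction to $\IC(F)$ is a surjective map $\rho$ from $\mathcal C_1$ to the cone complex of $F^{\Sigma_1}$, linear on each cone. Choose a refinement $\Sigma_0$ of $\Sigma_1$ in which the image of every cone of $\mathcal C_1$ is a union of cones.

Let $\Sigma$ refine $\Sigma_0$. The cones $\tau\cap\rho^{-1}(\sigma)$, for $\tau\in\mathcal C_1$ and $\sigma\in\Sigma$, form a subdivision $\mathcal C$ of $\mathcal C_1$. Each of its cones maps onto a cone of $\Sigma$. In particular rays map onto rays.

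Let $Y_2$ be the normalized graph of $Y_1\dashrightarrow F^\Sigma$. Over the generic points of the lc centres of $Y_1$, it is the toroidal modification given by $\mathcal C$. So its essential components are the rays of $\mathcal C$, and they dominate boundary divisors of $F^\Sigma$. Apply Lemma \ref{proj}(2) to $Y_2$, with these components as $S$ and with the ample divisor pulled back from $Y_1$. The resulting $Y_c$ is toroidal at the generic point of every lc centre.

Over these points, $Y=Y_{c'}\to Y_c$ is the relative ample model of a toric divisor, so it is toroidal. Its cones are simplicial because its boundary components are $\IQ$-Cartier. Thus every lc centre of $Y$ lies on as many boundary components as its codimension.

On a chart, the pull-back of a boundary component of $Y$ lies over a single $E_j$, because $\Sigma$ is strictly simplicial. It is a multiple of a reduced divisor, because $f^*E_j$ is reduced. These reduced divisors are the pieces of a simplicial model.
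\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $Y$ be as in Proposition \ref{global}, and cover $F^\Sigma$ by finitely many charts. Let $Z_1$ be the normalization of $F^\Sigma$ in a finite Galois extension of $\IC(F)$ that contains their function fields, and over which their generic families and all conjugates of these become isomorphic. Locally, $Z_1$ maps to a chart.

The normalization $\cX_1$ of $Y$ in the function field of the generic family is therefore locally a pull-back of a model. By Lemma \ref{flat}, $\cX_1\to Z_1$ is flat, with slc fibres and trivial dualizing sheaves. It is polarized by the pull-back of a multiple of the relatively ample divisor of $Y$.

Suppose that over a complete curve $C$, finite over its image in $Z_1$, the family is a product $X_0\times C$. Then $\lambda\cdot C=0$, so $C$ is contracted in $F^{\BB}$. We show that $E\cdot C=0$ for every boundary divisor $E$ of $F^\Sigma$. This is a contradiction, since a combination of these divisors is ample over $F^{\BB}$.

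Let $B$ be a boundary component of $Y$ over $E$. There are at least two such components, and the fibres are reduced. So in every fibre over a point of $E$, the preimage of $B$ contains some but not all of the irreducible components.

Suppose first that $C$ meets $E$ but does not map into it. Near a point $y$ of intersection, $B$ pulls back to a $\IQ$-Cartier divisor on $X_0\times C$ supported in $X_0\times\{y\}$. As $X_0$ is connected, this support meets, without containing, some component $V\times\{y\}$. On $V\times C$ we get a non-zero $\IQ$-Cartier divisor supported in codimension at least two, which is absurd.

Suppose next that $C$ maps into $E$. The curves $\{p\}\times C$, for $p\in X_0$, are numerically equivalent. Choose a smooth point $p$ of $X_0$ on a component that maps into a boundary component over $E$ other than $B$. The family is smooth along $\{p\}\times C$, so this curve misses the preimage of $B$. Hence every $B$ over $E$ has degree zero on these curves, and $E\cdot C=0$.
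\end{proof}

\subsection{Fine toroidal compactifications are modular}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Let $\Sigma$ refine $\Sigma_0$, choose $Y$ with simplicial models, and let $\cX_1\to Z_1$ be as above. By Proposition \ref{aut}, all its polarized fibres have finite automorphism groups.

Let $\mathcal N$ be the normalization of $F^\Sigma\times\Pol$ in $\cF$. It contains $\cF$ as a dense open substack. The family gives a dominant morphism $Z_1\to\mathcal N$. It is quasi-finite, because $Z_1\to F^\Sigma$ is finite and the automorphism groups are finite. Since $\mathcal N$ is normal, it is universally open. Its image $\overline\cF$ is thus an open Deligne--Mumford substack of $\mathcal N$ containing $\cF$.

To prove that $\overline\cF$ is separated, it suffices to consider maps $\Spec R\to\overline\cF$ from discrete valuation rings with generic point in $\cF$. After an extension of $R$, such a map lifts to $Z_1$. The family over $R$ is then normal and finite over $Y\times_{F^\Sigma}\Spec R$. So it is the normalization of this scheme in the generic fibre, with the polarization pulled back from $Y$. It is therefore determined by the generic point.

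Hence $\overline\cF$ is separated, and it is proper because $Z_1$ is. Its coarse space is finite and birational over the normal variety $F^\Sigma$, so it equals $F^\Sigma$.

The morphism $\overline\cF\to\Pol$ is representable by construction. If it is not quasi-finite, there is a complete curve $C\subset Z_1$ whose general polarized fibres are all isomorphic. Embed the fibres by a high power of the polarization. Their orbits in the Hilbert scheme have the same dimension,so none lies in the boundary of another. All fibres over $C$ are thus isomorphic, and the family becomes a product on a finite cover of $C$. This contradicts Theorem \ref{main}(2).
\end{proof}

\subsection{Modular compactifications are semitoroidal}

\begin{lem}\label{countable}
Let $(Z,z)$ be a chart with $k=1$ that carries a simplicial model. Consider all extensions of $X$ over arcs through $z$, polarized by a multiple of $h$, whose special fibre is slc with trivial dualizing sheaf. Only countably many polarized varieties occur as special fibres.
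\end{lem}

\begin{proof}
After extracting a root of $t_1$, we may assume that the arc $C$ has order one. By \eqref{bj} and \eqref{asym}, the form $\omega$ generates the relative dualizing sheaf of the given extension $\mathcal Y\to C$.

Let $\cX$ be a $\IQ$-factorial terminalization of the pulled-back simplicial model. We choose it once for each order of the root. The components $B$ of $f^*E_1$ are indexed by the lattice points with $\rho=1$ in the cones $\sigma_W$. By Proposition \ref{const}, the same points index the vertical divisors over $\mathcal Y$ of discrepancy zero. These divisors include the components of $X_z$ and those of the special fibre of $\mathcal Y$.

Each fibre $B_z$ is a non-empty union of components of $X_z$, and distinct $B$ give distinct components because $X_z$ is reduced. By counting, each $B_z$ is irreducible, and the $B_z$ are all the divisors just mentioned. So $\cX_C\dashrightarrow\mathcal Y$ is a birational contraction, and $\mathcal Y$ is the ample model of $D|_{\cX_C}$ for some divisor $D=aH+\sum c_BB$ with rational coefficients.

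Run a $D$-minimal model program over $Z$, and pass to the ample model $\cX'$. The smooth fibres over $Z^\circ$ are not changed. All the varieties that occur, including the bases of the flips, are models. The count above applies to their terminalizations, so on each of them the $B_z$ are irreducible.

A morphism between two of these models that does not contract $B$ is finite over the generic point of $B_z$, since the fibres have equal dimension. By normality it is an isomorphism there. Thus $\cX\dashrightarrow\cX'$ is an isomorphism at the generic point of every component of $X'_z$. It therefore restricts over $C$ to a $D$-non-positive birational contraction. It follows that $\cX'_C$ is the ample model of $D|_{\cX_C}$, and the special fibre of $\mathcal Y$ is $X'_z$.

There are countably many choices of the root and of $D$, and each $\Pic(X'_z)$ is countable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(4)]
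Let $\overline F$ be the coarse space of a modular compactification. Let $E$ be any toroidal boundary divisor, and let $E^\circ$ be its open stratum, which does not depend on the fan containing the ray of $E$.

We claim that the rational map to $\overline F$ is regular at each $p\in E^\circ$. By Proposition \ref{global}, some chart at $p$ carries a simplicial model. Every point of the fibre of the graph over $p$ is the limit of an arc. By Lemma \ref{countable} and quasi-finiteness, this fibre is countable, hence finite. Zariski's main theorem proves the claim.

Now take any $F^\Sigma$, and let $\mathfrak b$ be a base ideal of the map to $\overline F$, cosupported on the boundary. The order of $\mathfrak b$ along toroidal valuations is a rational piecewise linear function. Refine $\Sigma$ so that this function is linear on each cone. After replacing $\mathfrak b$ by a power and removing its fixed part, we may assume that the function is zero.

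Suppose that $\mathfrak b$ vanishes at some point, and choose a curve through that point meeting $F$. On a further refinement, the curve passes through an open stratum $E^\circ$. There the pull-back of $\mathfrak b$ is invertible, by the claim, and has order zero along $E$. So it is trivial, a contradiction. Hence $F^\Sigma\to\overline F$ is a morphism.

The direct image of the relative dualizing sheaf is a $\IQ$-line bundle on $\overline F$. Its pull-back to $F^\Sigma$ is $\lambda^n$, as one checks at the generic points of the boundary divisors using \eqref{bj} and \eqref{asym}. So every curve contracted in $\overline F$ is contracted in $F^{\BB}$, and we obtain $F^\Sigma\to\overline F\to F^{\BB}$.
\end{proof}

\begin{rem}
In every modular compactification, the fibre determines the type of the underlying point of $F^{\BB}$. By \eqref{asym}, its minimal lc centres on a dlt model have dimension $2n$ over $F$, dimension $n$ over the boundary curves, and dimension zero over the remaining cusps. For one-parameter degenerations this is in \cite{KLSV}.
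\end{rem}

\begin{rem}\label{open}
The fan $\Sigma_0$ and the assumption $n\geq2$ enter Theorem \ref{main}(3) only through the finiteness of the automorphism groups. For an arbitrary projective strictly simplicial fan, we do not know whether the family in Theorem \ref{main}(2) can be chosen with this property. For $K3$ surfaces the skeleton over a boundary curve is a segment, so Step 2 of Proposition \ref{aut} does not apply.
\end{rem}

\end{document}
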